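\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

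\title{A polynomial upper bound for the number of Sarkisov links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Cremona transformation of $\bP^n$ of degree $d$ is a composition of at most $Cd^c$ Sarkisov links, where $C$ and $c$ depend only on $n$. A bound of the same form holds for birational maps between any two fixed Mori fiber spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
All varieties are defined over $\bC$.

A {\it Mori fiber space} is a contraction $X\to S$ of a projective $\bQ$-factorial terminal variety such that $\dim S<\dim X$, $\rho(X/S)=1$, and $-K_X$ is ample over $S$. The Sarkisov program factors every birational map between Mori fiber spaces into elementary maps, called {\it Sarkisov links}.

This factorization was established by Corti \cite{Cor95} in dimension $3$ and by Hacon and M\textsuperscript{c}Kernan \cite{HM13} in all dimensions. Sarkisov's original procedure is now also known to terminate, by He \cite{He23} in dimension $4$, by Han, Liu, and Zhuang \cite{HLZ25} in dimension $5$, and by Hashizume \cite{Has26} in general.

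It is natural to ask how many links are needed for a map of given degree. For $\bP^2$, the Noether--Castelnuovo method is effective, and lengths of factorizations were studied in detail by Blanc and Furter \cite{BF19}. In higher dimensions, the proofs above rely on chain conditions or on finiteness of models, and they give no estimate in terms of the degree. We are not aware of a published estimate in any dimension $n\geq 3$.

We prove a polynomial bound in every dimension. Let $X$ and $Y$ be $n$-dimensional projective varieties with ample Cartier divisors $H_X$ and $H_Y$. The {\it degree} of a birational map $f: X\dashrightarrow Y$ is the number $(H_X^{n-1}\cdot H_Y)$, computed on a resolution of $f$.

\begin{thm}\label{mainthm}
For every $n\geq 2$ there is a constant $c$ with the following property. Let $X\to S$ and $Y\to T$ be $n$-dimensional Mori fiber spaces with ample Cartier divisors $H_X$ and $H_Y$. Then there is a constant $C$ such that every birational map $f: X\dashrightarrow Y$ of degree $d$ is, up to isomorphisms of Mori fiber spaces, a composition of at most
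$$Cd^{c}$$
Sarkisov links. These links contain at most $Cd^c$ flips, flops, and inverse flips in total.
\end{thm}

\begin{cor}\label{cor:cremona}
A Cremona transformation of $\bP^n$ of degree $d$ is a composition of at most $Cd^c$ Sarkisov links, where $C$ and $c$ depend only on $n$.
\end{cor}

We do not try to optimize $c$. The next example shows that polynomial growth cannot be avoided.

\begin{example}
Let $q$ be a polynomial in one variable of degree $d-1$ with distinct roots. The map
$$(x_1,\dots,x_n)\mapsto (x_1,\dots,x_{n-1},q(x_1)x_n)$$
has degree $d$ and contracts at least $d-1$ divisors. A Sarkisov link contracts at most one divisor, so at least $d-1$ links are needed.
\end{example}

\begin{remark}\label{rem:ideas}
We outline the proof. In \cite{HM13}, links correspond to vertices in a general plane section of the chamber decomposition of adjoint divisors on a resolution of $f$. Two difficulties arise in counting these vertices.
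\begin{enumerate}
\item The known bounds for resolution of singularities are far from polynomial.
\item Even when the Picard number is polynomially bounded, there can be exponentially many walls. A plane defined by small integers need not be general, and a small perturbation of it may split one vertex into many.
\end{enumerate}
For (1), we construct a singular model of polynomial degree which contains every divisor that can appear in the factorization (Theorem~\ref{thm:model}).

For (2), we show that a suitable translate of the plane meets only polynomially many walls (Theorem~\ref{thm:walls}). The normalized volume of a local Cox ring shows that every degenerate point is detected, with a polynomial margin, by one valuation. Such valuations produce linearly independent sections of one line bundle, so degenerate points of high rank are rare. The use of a random translate is borrowed from the isolation lemma \cite{MVV87} and from the smoothed analysis of the simplex method \cite{ST04}.
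\end{remark}

\begin{remark}\label{rem:compare}
Several steps have close predecessors. Han, Qi, and Zhuang \cite{HQZ25} bounded local volumes of models, and of relative cones over them, by global volumes and log canonical thresholds. Proposition~\ref{prop:key} applies their idea to a $\bZ^k$-graded ring. Corollary~\ref{cor:height} is a polynomial counterpart of the finiteness of extremal-ray functions in \cite{Has26}. Over $\bP^n$, a polynomial estimate like Theorem~\ref{thm:model}(1) was proved by Jiao \cite[Theorem~B]{Jia26}, also by projecting and comparing roots. We need in addition a polynomial bound for the model itself. For this we use fibrations in pointed rational curves, as in \cite{AdJ97, BP96}.
\end{remark}

\section{Preliminaries}\label{sec:prelim}
Our terminology is that of \cite{KM98, BCHM10}. The pullback of a Cartier divisor to a higher birational model is often denoted by the same letter.

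\subsection{Valuations and degrees}
A {\it valuation} means a positive rational multiple of $\ord_E$ for a prime divisor $E$ over the given variety. We write $A_{Z,B}(v)$ for its log discrepancy with respect to $(Z,B)$, and $A_Z(v)$ if $B=0$.

Let $V$ be a smooth projective variety of dimension $n$ with a very ample divisor $H$. For a divisor $D$ on a projective birational model $\mu: Z\to V$, put $\deg D=(\mu_*D\cdot H^{n-1})$.

\begin{lem}\label{lem:degree}
There is a constant $C$, depending only on $(V,H)$, such that the following hold for every valuation $v$.
\begin{enumerate}
\item If $G\geq 0$ is an $\bR$-divisor on $V$, then $v(G)\leq \deg G\cdot A_V(v)$, and $(C\deg G)H-G$ is nef.
\item If $\Xi$ is nef on $Z$, then $0\leq v(\mu^*\mu_*\Xi-\Xi)\leq \deg\Xi\cdot A_V(v)$.
\item If $\Xi_1,\dots,\Xi_n$ are nef on $Z$, then $(\Xi_1\cdots\Xi_n)\leq C\prod_i\deg\Xi_i$.
\end{enumerate}
\end{lem}
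\begin{proof}
The multiplicity of $G$ at any point is at most $\deg G$, which gives the first part of (1). The second part holds because the pseudo-effective classes of degree at most $1$ form a compact set.

The first inequality of (2) is the negativity lemma. For the second, take $0\leq G\sim_\bR\Xi+\epsilon H$ with $\epsilon>0$. Then $\mu^*\mu_*\Xi-\Xi=\mu^*\mu_*G-G\leq\mu^*\mu_*G$. Apply (1) and let $\epsilon\to 0$.

By (1) and (2), each $(C\deg \Xi_i)H-\Xi_i$ is pseudo-effective. Replacing the factors one at a time gives (3), with a larger $C$.
\end{proof}

\subsection{Asymptotic orders of vanishing}
For a big $\bQ$-divisor $L$ on a $\bQ$-factorial projective variety, put
$$\sigma_v(L)=\inf\{v(G)\mid 0\leq G\sim_\bQ L\}.$$
This extends to a continuous convex function on the cone of big numerical classes \cite{ELMNP06}. We use the following consequences of \cite[Corollaries~1.1.5 and 1.1.9]{BCHM10}.

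\begin{thm}\label{thm:bchm}
\begin{enumerate}
\item Let $(Z,B)$ be a klt pair with $Z$ smooth projective and $B$ a $\bQ$-divisor. Let $\Theta_1,\dots,\Theta_s$ be nef and big $\bQ$-divisors such that all $K_Z+B+\Theta_i$ are big. Then the convex hull of the $K_Z+B+\Theta_i$ is a finite union of rational polytopes on each of which all $\sigma_v$ are affine.
\item Let $Z'\to U$ be a projective birational morphism to a normal affine variety, and let $(Z',\Delta')$ be a $\bQ$-factorial klt pair with $K_{Z'}+\Delta'\sim_\bQ0$. Then for any Weil divisors $D_1,\dots,D_k$, the ring $\bigoplus_{m\in\bZ^k}H^0(Z',\sum m_iD_i)$ is finitely generated.
\end{enumerate}
\end{thm}

For (2), note that each $\pm D_i$ is linearly equivalent to an effective divisor, so a small positive multiple of it is a klt adjoint divisor.

\subsection{Normalized volumes}
Let $v$ be centered at a closed point $y$ of an $m$-dimensional variety. Put $\fa_\lambda(v)=\{g\in\OO_y\mid v(g)\geq\lambda\}$ and
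$$\vol(v)=\lim_{\lambda\to\infty}\frac{\operatorname{length}(\OO_y/\fa_\lambda(v))}{\lambda^m/m!}.$$

\begin{lem}\label{lem:nvol}
Let a torus act on an $m$-dimensional klt pair $(\cY,\Delta)$ and fix a closed point $y$. Then there is an invariant valuation $v$ centered at $y$ with $A_{\cY,\Delta}(v)^m\vol(v)\leq 2m^m$.
\end{lem}
\begin{proof}
The infimum of $A_{\cY,\Delta}(v)^m\vol(v)$ over real valuations centered at $y$ is at most $m^m$ by \cite[Appendix~A]{LX19}. It is attained by some $v_*$ \cite{Blu18}. This minimizer is unique up to scaling \cite[Theorem~1.1]{XZ21}, so it is invariant.

The ideals $\fa_p=\fa_p(v_*)$ are therefore invariant. They satisfy $\lct(\fa_p)\leq A_{\cY,\Delta}(v_*)/p$, and their multiplicities satisfy $e(\fa_p)/p^m\to\vol(v_*)$. Let $E$ compute $\lct(\fa_p)$ on an equivariant log resolution. Then $A_{\cY,\Delta}(E)^m\vol(\ord_E)\leq\lct(\fa_p)^me(\fa_p)$. Take $v=\ord_E$ for $p\gg0$.
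\end{proof}

\subsection{Sarkisov links}
We refer to \cite[\S1]{HM13} for the four types of links. The following is the part of \cite{HM13} that we need, stated for numerical classes.

\begin{thm}[{\cite[Theorems~3.3 and 3.7, Corollary~3.4, Lemmas~3.5 and 3.6]{HM13}}]\label{thm:HM}
Let $Z$ be a smooth projective variety. Let $\Theta:[0,1]^2\to N^1(Z)_\bR$ be an affine map with ample values such that $K_Z+\Theta$ is big at some point. After an arbitrarily small perturbation of $\Theta$, the following hold.
\begin{enumerate}
\item The locus $\mathcal E$ where $K_Z+\Theta$ is pseudo-effective is subdivided into finitely many convex polygons $\mathcal C_i$. Each $\mathcal C_i$ is the closure of the locus where a birational contraction $Z\dashrightarrow X_i$ is the ample model.
\item Suppose that an edge of $\mathcal C_i$ lies in $\partial\mathcal E$ and meets $(0,1)^2$. Then the ample model at its interior points is the base of a Mori fiber space structure on $X_i$, which is an output of a $K_Z$-MMP.
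\item If two such edges meet at a point of $(0,1)^2$, then the two Mori fiber spaces are isomorphic or are connected by a Sarkisov link. The link passes through the models $X_i$ of the polygons containing that point.
\end{enumerate}
\end{thm}

\section{An upper bound for the number of walls}\label{sec:walls}

This section contains the main counting argument. Fix a smooth projective variety $V$ of dimension $n$ and a very ample divisor $H$ on it. Given an integer $N\geq2$, the letter $P$ denotes a positive integer at most $CN^c$, where $c$ depends only on $n$ and $C$ only on $(V,H)$. Its value may change from one occurrence to the next, and it depends on no other data.

For $r\geq 2$, put $Q=[0,1]^2\times\{0\}\subset\bR^r$ and $\Omega_0=Q+(0,\frac5N)^r$.

\begin{thm}\label{thm:walls}
Let $\mu:Z\to V$ be a birational morphism from a smooth projective variety, and let $(Z,B)$ be klt. Let $H_0,\dots,H_r$ be nef Cartier divisors on $Z$, with $H_0$ big and $2\leq r\leq N$. For $x\in\bR^r$ put
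$$L(x)=K_Z+B+H_0+\sum_{j=1}^rx_jH_j.$$
Suppose that
\begin{itemize}
\item $NB$ is integral, and $B,H_0,\dots,H_r$ have degree at most $N$;
\item $\vol(L(x))\geq1$ for all $x\in\Omega_0$;
\item $A_{Z,B}(v)+\sigma_v(L(x))\geq A_V(v)/N$ for all $x\in\Omega_0$ and all valuations $v$.
\end{itemize}
Then there are a point $w\in[\frac2N,\frac3N]^r$, a convex open neighborhood $\mathcal N\subset\Omega_0$ of $Q+w$, and at most $P$ hyperplanes with the following property. On each connected component of the complement of these hyperplanes in $\mathcal N$, all the functions $\sigma_v(L(x))$ are affine.
\end{thm}

We keep these assumptions for the rest of the section, and put $\Omega=Q+(\frac1N,\frac4N)^r$.

\subsection{Walls}
For a valuation $v$, define
$$\varphi_v(x)=\sigma_v(L(x))+v(\mu^*\mu_*L(x)-L(x)).$$
The second term is affine in $x$, so $\varphi_v$ is convex. For rational $x$, the number $\varphi_v(x)$ is the infimum of $v(\mu_*G)$ over $0\leq G\sim_\bQ L(x)$.

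\begin{lem}\label{lem:lipschitz}
Suppose that $A_V(v)=1$. Then $\varphi_v$ is $P$-Lipschitz on $\Omega$. Moreover, $v(G)\leq P$ whenever $x\in\Omega$ is rational and $0\leq G\sim_\bQ L(x)$.
\end{lem}
\begin{proof}
On $\Omega_0$ we have $\deg L(x)\leq P$, so $0\leq\varphi_v\leq P$ by Lemma~\ref{lem:degree}(1). The first assertion follows by convexity, since $\Omega$ has distance $\frac1N$ from $\partial\Omega_0$.

By Lemma~\ref{lem:degree}(2), $G-\mu^*\mu_*G\leq K_{Z/V}+B$. Also $v(K_{Z/V}+B)=A_V(v)-A_{Z,B}(v)\leq1$. Hence $v(G)\leq v(\mu_*G)+1\leq P$.
\end{proof}

\begin{definition}
A hyperplane in $\bR^r$ is a {\it wall} if some $\varphi_v$ fails to be differentiable along a non-empty relatively open subset of it contained in $\Omega$. By Theorem~\ref{thm:bchm}(1), there are finitely many walls and they are rational. They cut $\Omega$ into cells, and every $\varphi_v$ is affine on the closure of each cell.

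A wall is {\it active at $x$} if it contains a cell of codimension one such that $x$ lies in the closure of the cell and some $\varphi_v$ is not differentiable along the cell.
\end{definition}

\subsection{Local structure of ample models}\label{sec:local}
Fix a rational point $x\in\Omega$ and write $L=L(x)$. Since $L-K_Z-B$ is nef and big, there is $0\leq\Theta\sim_\bQ L-K_Z-B$ such that $(Z,B+2\Theta)$ is klt. Put $\Delta=B+\Theta$. Then $A_{Z,\Delta}\geq\frac12A_{Z,B}$.

By \cite{BCHM10}, $(Z,\Delta)$ has a $\bQ$-factorial log terminal model $Z\dashrightarrow Z'$. Let $\pi:Z'\to\bar Z$ be the birational morphism to the ample model. For a divisor $D$ on $Z$, let $D'$ be its pushforward to $Z'$. Then
\begin{align}\label{eq:discrepancy}
A_{Z',\Delta'}(v)=A_{Z,\Delta}(v)+\sigma_v(L)\geq \frac{A_V(v)}{2N}.
\end{align}

For a $\bQ$-divisor $D$ on $Z$, let $\mathfrak b_p$ be the $\pi$-relative base ideal of $pD'$. Put
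$$\sigma^\pi_v(D)=\lim_p \frac{v(\mathfrak b_p)}{p},\qquad e_v(D)=\sigma^\pi_v(D)+\sigma^\pi_v(-D),$$
where $p$ runs over sufficiently divisible integers. Then $e_v$ is a seminorm, which we extend by continuity to $\bR$-divisors. For $m\in\bR^r$ we write $e_v(m)=e_v(\sum m_jH_j)$.

For a closed point $z\in\bar Z$, let $\Lambda_z$ be the space of $\bQ$-divisors $D$ on $Z$ such that $D'\sim_\bQ0$ over a neighborhood of $z$. It contains $L$. If the center of $v$ on $\bar Z$ contains $z$, then $e_v$ vanishes on $\Lambda_z$.

\begin{lem}\label{lem:width}
For $m\in\bQ^r$ and all sufficiently small $\tau>0$,
$$\varphi_v(x+\tau m)+\varphi_v(x-\tau m)-2\varphi_v(x)=\tau e_v(m).$$
In particular, $e_v(H_j)\leq P$ for $1\leq j\leq r$ if $A_V(v)=1$.
\end{lem}
\begin{proof}
Let $p$ and $q$ be the morphisms from a common resolution to $Z$ and $Z'$. The divisor $\Gamma(D)=p^*D-q^*D'$ is $q$-exceptional and linear in $D$. Every divisor contracted by $Z\dashrightarrow Z'$ has positive coefficient in $p_*\Gamma(L)$. So for a $\bQ$-divisor $D$ and small rational $\tau>0$, we have $p_*\Gamma(L+\tau D)\geq0$. Then pushforward identifies the effective $\bQ$-divisors in the classes $L+\tau D$ and $L'+\tau D'$. Hence
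$$\sigma_v(L+\tau D)=v(\Gamma(L+\tau D))+\sigma_v(L'+\tau D').$$
The relative section algebra of $D'$ is finitely generated by Theorem~\ref{thm:bchm}(2), and $L'$ is the pullback of an ample divisor on $\bar Z$. Therefore $\sigma_v(L'+\tau D')=\tau\sigma_v^\pi(D)$ for small $\tau$.

Apply this to $D=\pm\sum m_jH_j$. The last assertion follows from Lemma~\ref{lem:lipschitz}.
\end{proof}

The next proposition is the source of all our lower bounds for $e_v$.

\begin{prop}\label{prop:key}
Let $z\in\bar Z$ be a closed point. Let $D_1,\dots,D_k$ be Cartier divisors on $Z$ which are linearly independent modulo $\Lambda_z$, where $1\leq k\leq n+3$. Then there is a valuation $v$ centered at $z$, with $A_V(v)=1$, such that
$$\mathcal B=\Big\{m\in\bR^k \,\Big|\, e_v\Big(\sum m_iD_i\Big)\leq1\Big\}$$
has Euclidean volume at most $P$.
\end{prop}
\begin{proof}
{\bf Step 1.} We construct a klt singularity of dimension $n+k$ (compare \cite{GOST15}).

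Take an affine neighborhood $U$ of $z$ and a rational $q$-canonical form $\omega$ whose divisor on $\pi^{-1}(U)$ is $-q\Delta'$. Write $D(m)=\sum m_iD_i$, and put
$$\cR=\bigoplus_{m\in\bZ^k}\cR_m\subset\bC(Z)[t_1^{\pm1},\dots,t_k^{\pm1}],\qquad \cR_m=H^0(\pi^{-1}(U),D(m)')\,t^m.$$
This ring is finitely generated by Theorem~\ref{thm:bchm}(2). Every $\cR_m$ is nonzero because $\pi$ is birational. So $\cY=\operatorname{Spec}\cR$ has dimension $n+k$, and $\mathbb G_m^k$ acts on it.

For a prime divisor $E$ on $\pi^{-1}(U)$, define
$$\tilde v_E\Big(\sum g_mt^m\Big)=\min_m\big(\ord_E(g_m)+\mult_ED(m)'\big).$$
Then $\cR$ is the intersection of $\bC(Z)[t^{\pm1}]$ with the valuation rings of the $\tilde v_E$. So $\cY$ is normal. Moreover, each prime divisor on $\cY$ is given by some $\tilde v_E$ or by a height one prime of $\bC(Z)[t^{\pm1}]$. Put
$$\Delta_\cY=-\tfrac1q\dv_\cY\big(\omega\otimes(d\log t_1\wedge\dots\wedge d\log t_k)^{\otimes q}\big).$$

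An invariant valuation $\tilde v$ has the form $\tilde v(\sum g_mt^m)=\min(v(g_m)+\langle\xi,m\rangle)$, where $v$ is its restriction to $\bC(Z)$. If $\tilde v$ has a center on $\cY$, then $v$ is non-trivial. Indeed, otherwise $\langle\xi,m\rangle\geq0$ for all $m$, so $\xi=0$ and $\tilde v$ is trivial. Take a smooth model $Z''$ on which the center of $v$ is a divisor. On $Z''\times(\bP^1)^k$, the valuation $\tilde v$ is monomial with respect to this divisor and the toric boundary. Hence
\begin{align}\label{eq:coxdiscrepancy}
A_{\cY,\Delta_\cY}(\tilde v)=A_{Z',\Delta'}(v).
\end{align}
In particular, a divisor given by $\tilde v_E$ has coefficient $\mult_E\Delta'$ in $\Delta_\cY$. The other prime divisors have coefficient $0$. So $\Delta_\cY\geq0$. Applying Eq.~\eqref{eq:coxdiscrepancy} on an equivariant log resolution shows that $(\cY,\Delta_\cY)$ is klt.

Suppose that $gt^m\in\cR_m$ and $g't^{-m}\in\cR_{-m}$, and that $gg'$ is a unit at $z$. Then $\dv g+D(m)'=0$ over a neighborhood of $z$, so $m=0$ by independence. Therefore $\mathfrak m_z\oplus\bigoplus_{m\neq0}\cR_m$ is an ideal. It defines a fixed closed point $y\in\cY$.

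\medskip

{\bf Step 2.} We choose the valuation.

Take $\tilde v$ centered at $y$ as in Lemma~\ref{lem:nvol}. Its restriction $v$ is centered at $z$. Rescale so that $A_V(v)=1$. By Eq.~\eqref{eq:discrepancy} and Eq.~\eqref{eq:coxdiscrepancy}, we have $\vol(\tilde v)\leq P$.

Let $\bar L$ be the pushforward of $L$ to $\bar Z$, and let $p$ be sufficiently divisible. A nonzero section of $p\bar L$ corresponds to a section of $pL$, and its order along $v$ on $\bar Z$ is at most its order on $Z$. By Lemma~\ref{lem:lipschitz}, this order is less than $pP$. So $H^0(\bar Z,p\bar L)$ injects into $\OO_z/\fa_{pP}(v)$. Since $\vol(L)\geq1$, we get $\vol(v)\geq1/P$.

\medskip

{\bf Step 3.} We compare the two volumes.

Put $h(m)=\min\tilde v(\cR_m\setminus\{0\})\geq0$. This is a finite subadditive function on $\bZ^k$. Hence $h(m)=\bar h(m)+o(|m|)$, where $\bar h(m)=\lim_p h(pm)/p$. The function $\bar h$ differs from $\sigma_v^\pi(D(m))$ by a linear function of $m$. So
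$$\bar h(m)\leq\bar h(m)+\bar h(-m)=e_v(D(m)).$$
Let $\mathcal B_0\subset\mathcal B$ be a bounded convex set, and let $\lambda\gg0$. For each $m\in\lambda\mathcal B_0\cap\bZ^k$, some nonzero element of $\cR_m$ has value at most $2\lambda$. Multiplying these elements by $\cR_0$ gives
$$\operatorname{length}(\OO_y/\fa_{3\lambda}(\tilde v))\geq\#(\lambda\mathcal B_0\cap\bZ^k)\cdot\operatorname{length}(\OO_z/\fa_\lambda(v)).$$
Letting $\lambda\to\infty$, we see that $\mathcal B_0$ has volume at most $3^{n+k}\vol(\tilde v)/\vol(v)\leq P$.
\end{proof}

\begin{cor}\label{cor:robust}
Suppose that $\{H_j\}_{j\in J}$ is linearly independent modulo $\Lambda_z$, where $J\subset\{1,\dots,r\}$ and $1\leq|J|\leq n+3$. Then there is a valuation $v$ centered at $z$, with $A_V(v)=1$, such that $e_v(m)\geq|m|/P$ for all $m\in\bR^J$.
\end{cor}
\begin{proof}
Apply Proposition~\ref{prop:key}. By Lemma~\ref{lem:width}, $\mathcal B$ contains a ball of radius $1/P$ around $0$. As $\mathcal B$ is convex and has volume at most $P$, it lies in a ball of radius $P$.
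\end{proof}

\begin{cor}\label{cor:height}
There is $P_0\leq P$ such that every wall has an equation $\ell_0+\sum_{j=1}^r\ell_jx_j=0$ with $N\ell_0\in\bZ$, and with $\ell_j\in\bZ$ and $|\ell_j|\leq P_0$ for $j\geq1$.
\end{cor}
\begin{proof}
Choose a cell of codimension one in the wall along which some $\varphi_{v_0}$ is not differentiable. Let $x$ be a rational point in its relative interior, and let $z\in\bar Z$ be a closed point in the center of $v_0$.

Let $m\in\bZ^r$. If $m$ is parallel to the wall, then $e_v(m)=0$ for all $v$ by Lemma~\ref{lem:width}. So $\sum m_jH_j\in\Lambda_z$ by Proposition~\ref{prop:key} with $k=1$. If $m$ is not parallel to the wall, then $e_{v_0}(m)>0$, so $\sum m_jH_j\notin\Lambda_z$.

Since also $L(x)\in\Lambda_z$, the divisors $H_1,\dots,H_r$ and $N(K_Z+B+H_0)$ generate an infinite cyclic group modulo $\Lambda_z$. Let $D$ be a Cartier divisor representing a generator. Write
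$$H_j=\ell_jD,\qquad K_Z+B+H_0=\ell_0D\pmod{\Lambda_z}.$$
Then $N\ell_0$ and the $\ell_j$ are integers, and $\ell_0+\sum\ell_jx_j=0$ is an equation of the wall. Proposition~\ref{prop:key} gives $v$ centered at $z$ with $A_V(v)=1$ and $e_v(D)\geq1/P$. On the other hand, $|\ell_j|e_v(D)=e_v(H_j)\leq P$.
\end{proof}

\subsection{Counting by linear independence}
We use valuations to prove that sections are independent, as in \cite{JP14}.

\begin{lem}\label{lem:independent}
Let $p$ and $e$ be positive integers. Let $G_1,\dots,G_s$ be effective $\bQ$-divisors on $V$ of degree at most $e$. Let $v_1,\dots,v_s$ be valuations with $A_V(v_i)=1$, and let $c_1,\dots,c_s\in\bR$. Suppose that
$$v_i(G_j)-c_j\geq v_i(G_i)-c_i+\frac1p\qquad\text{for all }i\neq j.$$
Then $s\leq C(pe)^n$, where $C$ depends only on $(V,H)$.
\end{lem}
\begin{proof}
The multiplier ideal $\mathcal J_j=\mathcal J(V,pG_j)$ satisfies
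$$p\,v_i(G_j)-1<v_i(\mathcal J_j)\leq p\,v_i(G_j).$$
The first inequality follows from the definition. The second follows from subadditivity \cite[Theorem~9.5.20]{Laz04}, which gives $\OO_V(-qpG_j)\subset\mathcal J_j^q$ for divisible $q$.

By Lemma~\ref{lem:degree}(1) and \cite[Proposition~9.4.26]{Laz04}, there is an integer $a=O(pe)$ such that every $\mathcal J_j(K_V+aH)$ is globally generated. Choose a section $g_j$ of this sheaf with $v_j(g_j)=v_j(\mathcal J_j)$. Then
$$v_i(g_j)>v_i(g_i)+p(c_j-c_i)\qquad\text{for }i\neq j.$$
Suppose that there is a non-trivial linear relation among the $g_j$. Among the indices occurring in it, choose $i$ with $c_i$ minimal. Then $g_i$ is the only term of least order along $v_i$, which is impossible. So $s\leq h^0(V,K_V+aH)$.
\end{proof}

We will obtain the $G_j$ as follows. Let $x\in\Omega$ be rational and let finitely many valuations be given. A general divisor on the ample model of $L(x)$ contains none of their centers. It gives $0\leq G\sim_\bQ L(x)$ such that
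\begin{align}\label{eq:realize}
\deg G\leq P\quad\text{and}\quad v(\mu_*G)=\varphi_v(x)\text{ for all the given }v.
\end{align}

\begin{definition}
Let $x\in\Omega$ be rational, and fix the data of \S\ref{sec:local} for it. A set $J\subset\{1,\dots,r\}$ is {\it independent at $x$} if $\{H_j\}_{j\in J}$ is linearly independent modulo $\Lambda_z$ for some closed point $z\in\bar Z$. The {\it rank} of $x$ is the largest size of such a set.
\end{definition}

\begin{lem}\label{lem:highrank}
Let $M$ be a positive integer, let $|J|=n+3$, and let $x^0\in\bQ^r$. Then $J$ is independent at no more than $PM^n$ points of $\Omega\cap(x^0+\frac1{NM}\bZ^J)$.
\end{lem}
\begin{proof}
For each such point $x$, take $v_x$ as in Corollary~\ref{cor:robust}. Consider the subdifferential at $x$ of the restriction of $\varphi_{v_x}$ to $x^0+\bR^J$. By Lemma~\ref{lem:width}, it has width at least $1/P$ in every direction. So it contains a ball of radius $1/P$ around its centroid. By Lemma~\ref{lem:lipschitz}, it lies in the ball of radius $P$ around $0$.

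Hence there is a fixed set of at most $P$ vectors in $\bR^J$ such that each of these subdifferentials contains a ball of radius $1/P$ around a vector $u_x$ of the set. For any other point $x'$ under consideration,
$$\varphi_{v_x}(x')-\langle u_x,x'\rangle\geq\varphi_{v_x}(x)-\langle u_x,x\rangle+\frac{1}{PM}.$$
By Eq.~\eqref{eq:realize} and Lemma~\ref{lem:independent}, at most $PM^n$ points have the same $u_x$.
\end{proof}

\begin{lem}\label{lem:lowrank}
Let $M$ be a positive integer. Let $x\in Q+[\frac2N,\frac3N]^r$ be a point of $\frac1{NM}\bZ^r$ of rank at most $n+2$. Then at most $PM^n$ walls are active at $x$.
\end{lem}
\begin{proof}
Call a proper subspace $\Lambda\subset\bQ^r$ a {\it type} if $\Lambda=\{m\mid\sum m_jH_j\in\Lambda_z\}$ for some $z$. A type has a complement $\bQ^J$ with $|J|\leq n+2$.

By Lemma~\ref{lem:width}, $e_v(m)=0$ if and only if all affine pieces of $\varphi_v$ at $x$ have the same slope along $m$. So the kernel of $e_v$ is the intersection of the directions of the walls along which $\varphi_v$ breaks near $x$. Taking $z$ in the center of $v$, we see that every wall active at $x$ is parallel to some type $\Lambda$. A wall through $x$ parallel to $\Lambda$ is determined by its coefficients $(\ell_j)_{j\in J}$. By Corollary~\ref{cor:height}, there are at most $P$ such walls. It remains to show that there are at most $PM^n$ types.

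For each type $\Lambda$, choose $z$ and $J$ as above, and take $v_\Lambda$ as in Corollary~\ref{cor:robust}. The kernel of $e_{v_\Lambda}$ in $\bQ^r$ is exactly $\Lambda$. So $\Lambda$ is cut out by $|J|$ integral equations with coefficients at most $P_0$ in absolute value. Cramer's rule now gives two facts.
\begin{enumerate}
\item $\Lambda$ is spanned by $r$ integral vectors $m^1_\Lambda,\dots,m^r_\Lambda$ of norm at most $P$.
\item Every $m\in\bZ^r\setminus\Lambda$ is congruent modulo $\Lambda$ to a vector in $\bQ^J$ of norm at least $1/P$. Hence $e_{v_\Lambda}(m)\geq1/P$.
\end{enumerate}

If a wall does not contain $x$, then its equation has absolute value at least $\frac1{NM}$ at $x$. So we can take $\tau=\frac1{PM}$ such that all the segments $[x-\tau m_\Lambda^i,x+\tau m^i_\Lambda]$ lie in $\Omega$ and meet only walls through $x$. Every $\varphi_v$ is affine on both halves of each segment. By Lemma~\ref{lem:width},
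\begin{align*}
\psi_\Lambda(v):={}&\frac1{2r}\sum_{i=1}^r\big(\varphi_v(x+\tau m^i_\Lambda)+\varphi_v(x-\tau m^i_\Lambda)\big)\\
={}&\varphi_v(x)+\frac{\tau}{2r}\sum_{i=1}^re_v(m^i_\Lambda).
\end{align*}
Let $\Lambda\neq\Lambda'$ be types of the same dimension. Then some $m^i_{\Lambda'}$ is not in $\Lambda$. By (2),
$$\psi_{\Lambda'}(v_\Lambda)\geq\varphi_{v_\Lambda}(x)+\frac1{PM}=\psi_\Lambda(v_\Lambda)+\frac1{PM}.$$
Averaging divisors as in Eq.~\eqref{eq:realize}, we realize each $\psi_{\Lambda'}$ on all the $v_\Lambda$ by an effective $\bQ$-divisor of degree at most $P$. Lemma~\ref{lem:independent} shows that there are at most $PM^n$ types of each dimension.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:walls}}
Let $M$ be a positive integer, to be chosen below. Put
$$\mathcal W=\Big(\frac2N,\frac3N\Big]^r\cap\frac1{NM}\bZ^r,\qquad \mathcal Q=\bigcup_{1\leq q\leq2P_0^2}\Big(Q\cap\frac1{NMq}\bZ^r\Big).$$
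Then $|\mathcal W|=M^r$ and $|\mathcal Q|\leq PM^2$.

Call $w\in\mathcal W$ {\it bad} if some point of $\mathcal Q+w$ has rank at least $n+3$. Fix $y\in\mathcal Q$, a set $J$ of size $n+3$, and the coordinates $w_j$ for $j\notin J$. By Lemma~\ref{lem:highrank}, $J$ is independent at $y+w$ for at most $PM^n$ choices of the remaining coordinates. So the number of bad points is at most
$$PM^2\cdot r^{n+3}\cdot M^{r-n-3}\cdot PM^n\leq PM^{r-1}.$$
Here $P$ does not depend on $M$. Take $M$ to be this last $P$ plus $1$, and choose $w\in\mathcal W$ which is not bad.

Suppose that a wall is active at some point of $Q+w$. Intersect $Q+w$ with the closure of the corresponding cell. The result is a non-empty compact convex polygon, possibly degenerate, and the wall is active at all its points. A vertex $w+(a,b,0,\dots,0)$ of this polygon is cut out by two independent equations, each coming from a wall or from a side of the square. By Corollary~\ref{cor:height} and Cramer's rule, this vertex lies in $\mathcal Q+w$.

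Apply Lemma~\ref{lem:lowrank}, with $Mq$ in place of $M$, to each point of $\mathcal Q+w$. Since $M\leq P$, at most $P$ walls are active at points of $Q+w$. There are finitely many cells, so no other wall is active on a small convex neighborhood $\mathcal N$ of $Q+w$. This proves the theorem. \qed

\section{A lower bound for log discrepancies}\label{sec:model}

In this section, fix $(V,H)$ as before, and a normal projective variety $Y$ with a very ample divisor $H_Y$. The letter $P$ now denotes a positive integer at most $Cd^c$, where $c$ depends only on $n$ and $C$ only on the fixed data.

\begin{thm}\label{thm:model}
Let $f:V\dashrightarrow Y$ be a birational map of degree at most $d$. Then there are a number $P_1\leq P$ and a normal projective model $W\to V$ such that
\begin{itemize}
\item $f$ induces a morphism $W\to Y$;
\item $W$ has an ample and base point free Cartier divisor $H_W$ with $\deg H_W\leq P$;
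\item $W\to V$ has at most $P$ exceptional divisors.
\end{itemize}
Moreover, let $Z\to W$ be a resolution. Let $0\leq G\sim_\bQ K_Z+D+bH_Y$, where $D$ is the pullback of a $\bQ$-divisor on $V$ and $b\in\bQ$. Then for every prime divisor $E$ over $Z$:
\begin{enumerate}
\item $A_Z(E)+\ord_E(G)\geq A_V(E)/P_1$;
\item $A_Z(E)+\ord_E(G)\geq1+A_V(E)/P_1$ if $E$ is exceptional over $W$.
\end{enumerate}
\end{thm}

\subsection{Logarithmic forms}
For a set $\cF$ of nonzero polynomials in $x_1,\dots,x_n$, an {\it $\cF$-form} is a nonzero form $d\log g_1\wedge\dots\wedge d\log g_n$ with all $g_i\in\cF$. Such a form has at most a simple pole along any prime divisor on any normal model.

\begin{lem}\label{lem:forms}
Let $F\in\bC[x_1,\dots,x_n]$ be nonzero of degree at most $P$. After a linear change of coordinates, there is a set $\cF$ of at most $P$ nonzero polynomials, each of degree at most $P$, with the following properties. Let $U\subset\mathbb A^n$ be the locus where none of them vanishes.
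\begin{enumerate}
\item $F,x_1,\dots,x_n$ are units on $U$.
\item Every connected finite \'etale cover of $U$ is dominated by another one, $U'$, which has a smooth compactification $W'$ with simple normal crossing boundary $\partial'$ such that $\OO_{W'}(K_{W'}+\partial')$ is generated by the $\cF$-forms.
\end{enumerate}
\end{lem}
\begin{proof}
Starting from $F_n=F$, we define $F_i\in\bC[x_1,\dots,x_i]$ and sets $\cF_i$ by descending induction. After a linear change of $x_1,\dots,x_i$ and scaling, $F_i$ is monic in $x_i$. Let $\cF_i$ consist of $x_i(x_i-1)F_i$ and all its non-constant iterated derivatives with respect to $x_i$. Let $F_{i-1}$ be the discriminant, with respect to $x_i$, of the squarefree part of $\prod_{g\in\cF_i}g$.

Put $\cF=\bigcup_i\cF_i$. Each of the $n$ steps increases degrees polynomially. So the bounds hold, and (1) is clear.

Let $U_i\subset\mathbb A^i$ be the locus where no member of $\cF_1\cup\dots\cup\cF_i$ vanishes. We prove (2) for $U_i$ and this set by induction on $i$. The case $i=0$ is trivial.

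We recall some facts on toroidal compactifications \cite{KKMS73, AdJ97}. The normalization in a finite \'etale cover of the interior is again toroidal, by Abhyankar's lemma. There is a toroidal resolution with simple normal crossing boundary. A map to projective space whose coordinates are units on the interior becomes a morphism after a further toroidal modification. Under all these operations, the log canonical divisor pulls back to the log canonical divisor. In particular, to prove (2) it suffices to find one cover with a toroidal compactification whose log canonical sheaf is generated by the given forms.

Take $(W',\partial')$ for a cover $U'$ of $U_{i-1}$ over which all members of $\cF_i$ split into linear factors. Write $y=x_i$. The distinct roots $a_1,\dots,a_e$ and $\infty$ are disjoint sections of $U'\times\bP^1$, and $e\geq2$. Their cross-ratios are units on $U'$. Cross-ratios embed $\overline M_{0,e+1}$ into a product of projective lines \cite{GHP88}. So after a toroidal modification, our family extends to a stable pointed curve $\rho:\mathcal C\to W'$.

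Let $\mathcal S$ be the sum of the marked sections. Then $(\mathcal C,\rho^*\partial'+\mathcal S)$ is a toroidal compactification of $U'\times_{U_{i-1}}U_i$. Its log canonical sheaf is
$$\rho^*\OO_{W'}(K_{W'}+\partial')\otimes\omega_{\mathcal C/W'}(\mathcal S).$$
The second factor is generated by the forms $dy/(y-a_j)$. Indeed, it is globally generated on each fiber, and these forms restrict to a basis of its sections there, as one sees from their residues. It remains to show that it is also generated by the forms $(g'/g)\,dy$ for $g\in\cF_i$, where $g'=\partial g/\partial y$. These are linear combinations of the previous forms, so they are regular sections.

Take a closed point of $\mathcal C$ and a valuation $v$ centered at it. Let $dy/(y-a)$ be one of the previous forms which is a generator at this point. Then $v(y-a)$ is maximal among the $v(y-a_j)$. Consider the disc $\mathbb D=\{b\mid v(y-b)\geq v(y-a)\}$.

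If a polynomial has $s\geq1$ roots in $\mathbb D$, counted with multiplicity, then its derivative has $s-1$. To see this, rescale $\mathbb D$ to the unit disc and reduce to the residue field, which has characteristic zero.

Let $g\in\cF_i$ have least degree among the members with a root in $\mathbb D$. Then $g$ has exactly one root $b$ in $\mathbb D$, and $v(y-b)=v(y-a)$ by maximality. In the expansion of $g'/g$ as a sum of terms $1/(y-a_j)$, the term $1/(y-b)$ is the only one of least value. So $v(g'/g)=-v(y-a)$. Hence $(g'/g)\,dy$ is a generator at the given point.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:model}}

{\bf Step 1.} We construct a log canonical pair of polynomial degree.

Fix a finite morphism $p:V\to\bP^n$ with $p^*\OO(1)=\OO_V(H)$. A basis of $H^0(Y,H_Y)$ gives sections $s_i$ of a line bundle on $V$ of degree at most $d$, and these sections define $f$. Choose a polynomial $F$ of degree at most $P$ which vanishes on the affine parts of the branch locus of $p$ and of all $p(\dv s_i)$. Apply Lemma~\ref{lem:forms}.

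Let $\Sigma$ be the pullback to $V$ of the sum of the hyperplane at infinity and the hypersurfaces $(g=0)$ for $g\in\cF$. Then $\Sigma\sim eH$ with $e\leq P$. The complement $U_V=p^{-1}(U)$ of its support is \'etale over $U$.

Let $W_0\to V$ be the normalization of the joint graph of $f$ and of the map defined by the $\cF$-forms. It is an isomorphism over $U_V$. Let $\partial$ be the reduced preimage of $\Sigma$. The $\cF$-forms generate an invertible sheaf $\mathcal K$ on $W_0$. We claim that
$$\mathcal K=\OO_{W_0}(K_{W_0}+\partial).$$

This holds over $U_V$ by Lemma~\ref{lem:forms}(2). Take $(W',\partial')$ as in that lemma for the cover $U_V$. The functions $x_i$ and $s_i/s_j$ are units on $U'$. So after a toroidal modification, $W'$ maps to $\bP^n$, hence to $V$, and to $Y$. As the $\cF$-forms generate an invertible sheaf on $W'$, we get a generically finite surjection $W'\to W_0$.

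Each component of $\partial$ is dominated by a component of $\partial'$. Some $\cF$-form has a pole along the latter, and hence along the former. All poles of $\cF$-forms are simple, so the claim follows.

For a prime divisor $E$ over $V$, put
$$\alpha(E)=A_{W_0,\partial}(E)=\min_\omega(1+\ord_E\omega),\qquad\lambda(E)=\ord_E(\Sigma),$$
where $\omega$ runs over the $\cF$-forms. Both numbers are non-negative integers. Since $\dv_V\omega\geq-\Sigma$,
\begin{align}\label{eq:AV}
A_V(E)\leq\alpha(E)+\lambda(E).
\end{align}

The divisor $H_{W_0}=H+H_Y+K_{W_0}+\partial$ is Cartier, ample, and base point free, and it has degree at most $P$. By Lemma~\ref{lem:degree}(3), $P_2:=(\Sigma\cdot H_{W_0}^{n-1})\leq P$. Hence $\Sigma\leq P_2\partial$ on $W_0$.

\medskip

{\bf Step 2.} We extract all divisors $E$ with $\alpha(E)=0$ and $\lambda(E)\leq2P_2$.

For such an $E$, some $\cF$-form $d\log g_1\wedge\dots\wedge d\log g_n$ has a pole along $E$. Put $\nu_i=\ord_E(g_i)$. Then
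$$|\nu_i|\leq\lambda(E)\deg g_i\leq P_3:=2P_2\max_{g\in\cF}\deg g.$$
The $\nu_i$ are not all zero, say $\nu_1\neq0$. The functions $u_i=g_i^{\nu_1}g_1^{-\nu_i}$ for $i\geq2$ are units along $E$. The residue of our form is a constant multiple of $(d\log u_2\wedge\dots\wedge d\log u_n)|_E$, and it is nonzero. So the $u_i|_E$ are algebraically independent.

Let $W\to W_0$ be the normalization of the joint graph of all functions $g^ah^b$ with $g,h\in\cF$ and $|a|,|b|\leq P_3$. Every $E$ as above has a center of dimension $n-1$ on $W$, so it is a divisor on $W$.

Let $H_W$ be the sum of $H_{W_0}$ and the pullbacks of $\OO_{\bP^1}(1)$ by these functions. It is ample and base point free, and it has degree at most $P$. The morphism $W\to V$ is an isomorphism over $U_V$. So it has at most $(\Sigma\cdot H_W^{n-1})\leq P$ exceptional divisors.

\medskip

{\bf Step 3.} We prove the inequalities with $P_1=2P_2$.

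Let $G_0$ be the pushforward of $G$ to $W_0$. Since $D+bH_Y$ is pulled back from $W_0$, the divisor $K_{W_0}-G_0$ is $\bQ$-Cartier and pulls back to $K_Z-G$. So $G_0+\partial$ is $\bQ$-Cartier, and $G_0+\partial\geq\Sigma/P_2$. Writing $\alpha=\alpha(E)$ and $\lambda=\lambda(E)$, we get
$$A_Z(E)+\ord_E(G)=\alpha+\ord_E(G_0+\partial)\geq\alpha+\frac{\lambda}{P_2}.$$
Together with Eq.~\eqref{eq:AV}, this gives (1).

Now let $E$ be exceptional over $W$. Then $\alpha+\lambda\geq A_V(E)\geq2$. By this and Step 2, one of the following holds: $\alpha\geq2$; $\alpha=1$ and $\lambda\geq1$; $\alpha=0$ and $\lambda>2P_2$. In each case
$$\alpha+\frac\lambda{P_2}\geq1+\frac{\alpha+\lambda}{2P_2}.$$
This gives (2). \qed

\section{Upper bound for the number of Sarkisov links}\label{sec:links}

We now work in the setting of Theorem~\ref{mainthm}. Changing $H_X$ and $H_Y$ changes degrees by a bounded factor. So we may assume that $H_X$ is very ample and that
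$$H_X=p(-K_X+\phi^*H_S),$$
where $\phi:X\to S$ is the given contraction, $H_S$ is ample, and $p\geq2$. We choose $H_Y$ in the same way.

Fix a resolution $V\to X$ and a very ample divisor $H$ on $V$. A fixed multiple of $H_X$ minus $H$ is effective on $V$, so the induced map $V\dashrightarrow Y$ has degree $O(d)$. We use $P$ as in Section~\ref{sec:model}, with $C$ depending on all these fixed data.

\subsection{A reduction step}
We first check that small perturbations do not change the two given Mori fiber spaces.

\begin{lem}\label{lem:ends}
There is $\epsilon_X>0$ with the following property. Let $g:Z\to X$ be a resolution, and let $\Xi$ be a nef class on $Z$ with $(\Xi\cdot H_X^{n-1})<\epsilon_X$. Then there is $\tau\in(0,1)$ such that $K_Z+aH_X+\Xi$ is not pseudo-effective for $a<\tau$, has ample model $S$ for $a=\tau$, and has ample model $X$ for $a>\tau$.
\end{lem}
\begin{proof}
The class $g_*\Xi$ is pseudo-effective of small degree, so it is small in $N^1(X)_\bR$. Since $\rho(X/S)=1$, we can write $g_*\Xi=\beta H_X+\phi^*\Xi_S$ with $\beta$ and $\Xi_S$ small. Put $\tau=\frac1p-\beta$. Then
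$$K_X+\tau H_X+g_*\Xi=\phi^*(H_S+\Xi_S),$$
and $H_S+\Xi_S$ is ample. It remains to show that the exceptional divisor $K_Z+\Xi-g^*(K_X+g_*\Xi)$ is effective.

We have $A_X\geq A_V$ because $X$ is terminal. The proof of Lemma~\ref{lem:degree}(2), with effective divisors on $X$ pulled back to $V$, gives
$$\ord_E(g^*g_*\Xi-\Xi)\leq C\epsilon_XA_X(E)$$
for a fixed $C$. If $E$ is exceptional over $X$, then $A_X(E)\geq1+1/i$, where $i$ is the Cartier index of $K_X$. So $A_X(E)-1\geq C\epsilon_XA_X(E)$ for small $\epsilon_X$, as required.
\end{proof}

Define $\epsilon_Y$ in the same way. The next proposition reduces Theorem~\ref{mainthm} to counting the vertices of a line arrangement.

\begin{prop}\label{prop:plane}
There are a smooth projective variety $Z$ resolving $f$ and a non-empty open set of affine maps $\Theta:[0,1]^2\to N^1(Z)_\bR$ with the following properties.
\begin{enumerate}
\item $\Theta$ has ample values, and $K_Z+\Theta(1,1)$ is big.
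\item For $a,b\in[0,1]$, the classes $\Xi=\Theta(a,0)-aH_X$ and $\Xi'=\Theta(0,b)-bH_Y$ are ample, with $(\Xi\cdot H_X^{n-1})<\epsilon_X$ and $(\Xi'\cdot H_Y^{n-1})<\epsilon_Y$.
\item At most $P$ lines cut $(0,1)^2$ into open regions, on each of which either $K_Z+\Theta$ is nowhere pseudo-effective, or it is big and all $\sigma_v(K_Z+\Theta)$ are affine.
\end{enumerate}
\end{prop}
\begin{proof}
{\bf Step 1.} We construct $Z$ and enough nef divisors of polynomial degree.

Take $W$, $H_W$, and $P_1$ as in Theorem~\ref{thm:model}. Let $\nu:\widetilde W\to W$ be a resolution on which the strict transform $E$ of each exceptional divisor of $W\to V$ is smooth. By Grauert--Riemenschneider vanishing, the sequence
$$0\to\nu_*\omega_{\widetilde W}\to\nu_*\omega_{\widetilde W}(E)\to\nu_*\omega_E\to0$$
is exact. By Kawamata--Viehweg vanishing, the outer terms have no higher cohomology after twisting by a positive multiple of $H_W$. So the same is true for the middle term. By \cite[Theorem~1.8.5]{Laz04}, all three terms become globally generated after twisting by $(n+1)H_W$. Hence the base loci of
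$$|K_{\widetilde W}+(n+1)H_W|\quad\text{and}\quad|K_{\widetilde W}+E+(n+1)H_W|$$
lie over a subset of codimension at least $2$ in $W$.

Let $Z\to\widetilde W$ resolve these systems, and let $M_0$ and $M_E$ be their moving parts. These are nef of degree at most $P$. Moreover, $M_E-M_0\sim E$ modulo divisors exceptional over $W$. We may take $Z\to W$ to be a composition of blow-ups over a subset of codimension at least $2$. Then there is an effective divisor $F_0$, whose components are exactly the divisors exceptional over $W$, such that $-F_0$ is ample over $W$.

Let $H_1=H_X$, $H_2=H_Y$, and $H_3=H_W$. Let $H_4,\dots,H_r$ consist of $M_0$, all the $M_E$, and a fixed basis of $N^1(V)_\bR$ formed by very ample divisors. Then $r\leq P$ and $\deg H_j\leq P$. The $H_j$ and the components of $F_0$ span $N^1(Z)_\bR$.

Let $N\leq P$ be a large integer; each condition imposed on it below holds once $N$ exceeds a polynomial bound. Put
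$$L(x)=K_Z+\frac1NH+\sum_{j=1}^rx_jH_j.$$
Let $x\in\Omega_0$ and $s\geq0$ be rational, and let $0\leq G\sim_\bQ L(x)+sH$. Write $\sum x_jH_j=aH_X+bH_Y+\Xi$, where $a,b\in\bQ$ and $\Xi$ is nef of degree at most $\frac5N\sum\deg H_j$. With $\mu:Z\to V$, Theorem~\ref{thm:model} applies to $G+\mu^*\mu_*\Xi-\Xi$. If $N\geq P_1(1+5\sum\deg H_j)$, then Lemma~\ref{lem:degree}(2) gives
\begin{align}
A_Z(v)+v(G)&\geq A_V(v)/N&&\text{for every valuation }v,\label{eq:margin1}\\
\mult_EG&\geq1/N&&\text{for every component }E\text{ of }F_0.\label{eq:margin2}
\end{align}

\medskip

{\bf Step 2.} The divisor $L(x)$ need not be big, so we apply Theorem~\ref{thm:walls} on a $\bP^1$-bundle.

Let $V^+=\bP(\OO_V\oplus\OO_V(H))$, with a fixed very ample divisor. Let $\rho:Z^+=Z\times_VV^+\to Z$ be the projection. There are disjoint sections $S_0$ and $S_\infty$ with
$$S_\infty\sim S_0+\rho^*H,\qquad K_{Z^+}\sim\rho^*K_Z-S_0-S_\infty.$$
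The divisor $S_\infty$ is nef with volume $(H^n)\geq 1$. Put
$$B^+=\Big(1-\frac1N\Big)S_0,\qquad H_0^+=(n+4)S_\infty,\qquad H_j^+=\rho^*H_j.$$
The first assumption of Theorem~\ref{thm:walls} holds for large $N$. The corresponding adjoint divisor is
$$L^+(x)\sim_\bR\rho^*L(x)+\kappa S_\infty,\qquad\kappa=n+3-\frac1N.$$
Since $K_V+(n+1)H$ is pseudo-effective, so is $L^+(x)-S_\infty$. Hence $\vol(L^+(x))\geq1$. For rational $x$ and divisible $q$,
\begin{align}\label{eq:sections}
H^0(Z^+,qL^+(x))=\bigoplus_{j=0}^{q\kappa}H^0(Z,qL(x)+jH)\cdot z_0^jz_\infty^{q\kappa-j},
\end{align}
where $z_0$ and $z_\infty$ are the equations of $S_0$ and $S_\infty$.

To check the third assumption, let $v^+$ be a valuation on $Z^+$ and let $v$ be its restriction to $\bC(Z)$. If $v$ is trivial, we take its log discrepancies to be $0$. The number
$$\beta=A_{Z^+}(v^+)-A_Z(v)=A_{V^+}(v^+)-A_V(v)$$
is unchanged when $Z$ is replaced by a higher smooth model. We have $\beta\geq v^+(S_0)$. This is clear if $v$ is trivial. Otherwise, pass to a model where the center of $v$ is a smooth divisor $E$, and use that $(Z^+,S_0+\rho^*E)$ is lc. So $A_{Z^+,B^+}(v^+)\geq A_Z(v)+\beta/N$. By Eq.~\eqref{eq:margin1} and Eq.~\eqref{eq:sections}, we have $A_Z(v)+\sigma_{v^+}(L^+(x))\geq A_V(v)/N$. Therefore
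$$A_{Z^+,B^+}(v^+)+\sigma_{v^+}(L^+(x))\geq A_{V^+}(v^+)/N.$$

Thus Theorem~\ref{thm:walls} applies. It gives $w$, $\mathcal N$, and at most $P$ hyperplanes. Let $\mathcal N'$ be a connected component of their complement in $\mathcal N$. By Eq.~\eqref{eq:sections},
$$\sigma_{\ord_{S_0}}(L^+(x))=\min\{s\geq0\mid L(x)+sH\text{ is pseudo-effective}\}.$$
This function is affine and non-negative on the open set $\mathcal N'$. So it is either positive or identically zero there. In the first case, $L(x)$ is nowhere pseudo-effective on $\mathcal N'$. In the second case, $L(x)$ is pseudo-effective on $\mathcal N'$. It is then big, because $H_1$ is big and $\mathcal N'$ is open.

Assume the second case. For a valuation $v$ on $Z$ and a positive integer $u$, let $v_u$ be its monomial extension with $v_u(S_0)=u$. By Eq.~\eqref{eq:sections},
$$\sigma_{v_u}(L^+(x))=\min_{0\leq s\leq\kappa}\big(\sigma_v(L(x)+sH)+us\big).$$
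The function $\sigma_v$ is convex and locally Lipschitz on the big cone. So near any given point of $\mathcal N'$, the minimum is attained at $s=0$ once $u\gg0$. Hence every $\sigma_v(L(x))$ is affine on $\mathcal N'$.

\medskip

{\bf Step 3.} We define $\Theta$.

For $0<\epsilon\ll1$, put
$$\Theta_0(a,b)=aH_X+bH_Y+\Xi_0,\qquad\Xi_0=\frac1NH+\sum w_jH_j-\epsilon F_0.$$
The class $\Xi_0$ is ample because $w_3H_W-\epsilon F_0$ is ample. Its degree is at most $(\deg H+3\sum\deg H_j)/N$. By Lemma~\ref{lem:degree}(3), $\Theta_0$ satisfies (2) for large $N\leq P$. By Lemma~\ref{lem:ends} it also satisfies (1). Both conditions are open.

Consider the affine maps $\Theta$ near $\Theta_0$ which can be written as
$$K_Z+\Theta(a,b)\equiv L(x(a,b))-F(a,b).$$
Here $x:[0,1]^2\to\mathcal N$ is an affine map whose image lies in none of our hyperplanes. The divisor $F(a,b)$ depends affinely on $(a,b)$, has the same components as $F_0$, and has coefficients in $(0,\frac1N)$. Since the $H_j$ and the components of $F_0$ span $N^1(Z)_\bR$, these maps $\Theta$ form a non-empty open set.

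If $L(x)$ is not pseudo-effective, then neither is $L(x)-F$. If $L(x)$ is big, then Eq.~\eqref{eq:margin2} shows that $L(x)-F$ is big and
$$\sigma_v(L(x)-F)=\sigma_v(L(x))-v(F).$$
So the preimages of our hyperplanes under $x$ give the lines in (3).
\end{proof}

\subsection{Proof of Theorem~\ref{mainthm}}
Choose $\Theta$ as in Proposition~\ref{prop:plane} such that the conclusions of Theorem~\ref{thm:HM} also hold. Let $m\leq P$ be the number of lines in Proposition~\ref{prop:plane}(3).

By Proposition~\ref{prop:plane}(1)(2) and Lemma~\ref{lem:ends}, $K_Z+\Theta$ is big at $(1,0)$, $(0,1)$, and $(1,1)$, and it is not pseudo-effective at $(0,0)$. Since $\mathcal E$ is convex, $\partial\mathcal E\cap(0,1)^2$ is a polygonal arc from the side $b=0$ to the side $a=0$.

Lemma~\ref{lem:ends} applies at all points close to the side $b=0$. So the first edge of the arc corresponds to $X\to S$. Similarly, the last edge corresponds to $Y\to T$. By Theorem~\ref{thm:HM}, following the arc factors $f$ into Sarkisov links, with at most one link for each vertex of the polygons $\mathcal C_i$ on the arc. All the Mori fiber spaces involved are outputs of a $K_Z$-MMP, so they are $\bQ$-factorial and terminal.

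Consider a region of the line arrangement on which $K_Z+\Theta$ is big. Take a resolution dominating the finitely many ample models that occur. On it, the positive part of $K_Z+\Theta$ is semiample. It depends affinely on the point of the region, because all $\sigma_v$ do. Its degree on any curve is then a non-negative affine function on an open set, so it vanishes everywhere or nowhere. Hence the ample model is constant on the region.

It follows that every $\mathcal C_i$ is a union of closures of regions. So each of its vertices in $(0,1)^2$ lies on two distinct lines of the arrangement. There are at most $m^2$ such points, and at most $2m$ polygons meet at each of them. Therefore the factorization has at most $m^2$ links, and these contain at most $2m^3$ flips, flops, and inverse flips. \qed

\medskip

Corollary~\ref{cor:cremona} is the case where $X=Y=\bP^n$ and $H_X$, $H_Y$ are hyperplanes.

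\end{document}
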